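\documentclass[10pt, leqno]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Bell numbers modulo a prime]{On the distribution of the Bell and complementary Bell numbers modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a large prime. The Bell numbers and the complementary Bell numbers are periodic modulo $p$, and their least periods are conjectured to be about $p^{p-1}$. We prove unconditionally that both sequences are equidistributed modulo $p$ in every interval of length $\exp((\log p)^{100})$, and that the exponent $100$ cannot be lowered below $2$. In particular, every residue occurs at an index which is quasi-polynomial in $p$, where the previous bound was exponential. We also treat squarefree moduli, and give applications to the open case of Wilf's conjecture, to prime divisors, and to square values.
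\end{abstract}

\maketitle

\section{Introduction}

Write $S(n,j)$ for the number of partitions of an $n$-element set into $j$ blocks, so that $x^n=\sum_j S(n,j)(x)_j$ with $(x)_j=x(x-1)\cdots(x-j+1)$. For an integer $a$, put
\[B_n(a):=\sum_{j=0}^n S(n,j)a^j .\]
The choice $a=1$ gives the Bell numbers $B_n$, and $a=-1$ gives the complementary Bell numbers $f(n)$.

Wilf conjectured that $n=2$ is the only zero of $f$. De Wannemacker, Laffey and Osburn \cite{dlo} located the zeros of $f$ modulo $2^{22}$ and so confined the zeros of $f$ to two residue classes. It is now known that there is at most one counterexample \cite{an}, \cite{adm}, \cite{dm}, and Campbell \cite{cam} has shown that $f$ takes each value finitely often. All of this rests on the prime $2$.

Much less is known modulo a large prime $p$. With $N_p=(p^p-1)/(p-1)$, the sequences $B_n$ and $f(n)$ have periods $N_p$ and $2N_p$, and these are conjectured to be minimal (see \cite{lps}, \cite{mnw} and \cite[Section 3]{dlo}). A period is therefore far too long to inspect. One would like to know how soon, and how often, $p$ divides $f(n)$, or more generally how a given residue is distributed. Even if the conjecture on the period is granted, the classical Gauss sum estimates \cite[Chapter 8]{ln} require intervals longer than $p^{p/2}$, and the sum-product estimates of Bourgain and Chang \cite{bc} require length $p^{\epsilon p}$. The closest unconditional result known to us is due to Shparlinski \cite{shp}, and gives the following.

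\begin{thm}\label{old}
Every residue class modulo $p$ contains a Bell number $B_n$ with $n<4^p$.
\end{thm}

Our aim is to replace $4^p$ by a quasi-polynomial function of $p$, and existence by an asymptotic formula which holds in every interval.

\begin{thm}\label{main}
There is an absolute constant $p_0$ with the following property. Let $p\geq p_0$ be a prime not dividing $a$, and let $M\geq 0$ and
\[N\geq\exp\bigl((\log p)^{100}\bigr)\]
be integers. Then for $1\leq s\leq p$ and all integers $c_0,\dots,c_{s-1}$, the number of $n\in[M,M+N)$ such that
\[B_{n+i}(a)\equiv c_i \bmod p\qquad(0\leq i<s)\]
differs from $N/p^s$ by at most $9N\exp\bigl(-(\log p)^{3/2}\bigr)$.
\end{thm}

Thus $p$ divides $f(n)$ for a proportion $(1+o(1))/p$ of the integers in any such interval, and every block of residues of fixed length has its expected frequency. The statement is false if $100$ is replaced by a number less than $2$, so the range is best possible apart from the exponent, which we have not optimized. The underlying estimate is for exponential sums of length $\exp((\log\log q)^{100})$ in the field with $q=p^p$ elements. We prove neither Wilf's conjecture nor the conjecture on the period, and we use no information about the period.

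In Section 2 we show that a suitable random product of linear polynomials has few large Fourier coefficients, and deduce Theorem \ref{main}. In Section 3 we show that shorter intervals can fail, and extend the result to squarefree moduli. Section 4 contains three applications.

\section{Proof of Theorem 1.2}

The proof has three steps. We first write $B_n(a)$ as a trace, so that certain shifts of $n$ become multiplications by polynomials of small degree. We then discard a thin set of degenerate $n$. The main step, Proposition \ref{few}, shows that averaging over these shifts produces cancellation for all other $n$.

Throughout, $p$ is a sufficiently large prime, $e_p(y)=e^{2\pi iy/p}$, and $P_r$ is the space of polynomials over $\F_p$ of degree less than $r$. Let $\theta$ be a root of the irreducible polynomial $x^p-x-a$, let $K=\F_p(\theta)$, and let $\Tr$ be the trace from $K$ to $\F_p$. The conjugates of $\theta$ are $\theta^{p^j}=\theta+ja$. Summing over them gives
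\begin{equation}\label{tr}
\Tr(\theta^j)=0\quad(0\leq j\leq p-2),\qquad \Tr(\theta^{p-1})=-1 .
\end{equation}
For $Y=\prod_{0\leq j<p}(x+ja)^{e_j}$ put $\nu(Y)=\sum e_jp^j$. Then
\begin{equation}\label{nu}
Y(\theta)=\theta^{\nu(Y)} .
\end{equation}
The next lemma is well known (see \cite{bb} for $a=1$).

\begin{lem}\label{trace}
There is $\alpha_0\in K^*$ such that $B_n(a)\equiv\Tr(\alpha_0\theta^n)\bmod p$ for all $n\geq0$. Moreover, $\alpha_0\theta^{M_0}\in\F_p^*$ for some $M_0\geq 0$.
\end{lem}

\begin{proof}
Define a linear form $\Lambda$ on $\F_p[x]$ by $\Lambda((x)_j)=a^j$, so that $\Lambda(x^n)=B_n(a)$. Testing on $Y=(x)_i$ shows that $\Lambda((x)_jY(x-j))=a^j\Lambda(Y)$. For $j=p$ this says that $\Lambda$ vanishes on the multiples of $x^p-x-a$. Hence $\Lambda(Y)=\Tr(\alpha_0Y(\theta))$ for some $\alpha_0\neq0$. For $j=1$ it gives $(\alpha_0\theta)^{p^i}=a\alpha_0$, where $ia\equiv1\bmod p$ and $0<i<p$. So the order of $\alpha_0$ in $K^*/\langle\theta\rangle\F_p^*$ divides both $p^i-1$ and $N_p$, and these integers are coprime.
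\end{proof}

Given $\rho\geq1$, call $g\in K^*$ \emph{degenerate} if there is a nonzero $F\in P_\rho$ such that $\Tr(gF(\theta)Y(\theta))=0$ for all $Y\in P_{2\rho}$.

\begin{lem}\label{deg}
Let $5\rho\leq p$, $N\geq p^{5\rho}$ and $\alpha\in K^*$. Then $\alpha\theta^n$ is degenerate for at most $3p\,2^{-\rho}N$ of any $N$ consecutive integers $n$.
\end{lem}

\begin{proof}
Suppose that $\alpha\theta^n$ is degenerate. By (\ref{tr}) we may write $\alpha\theta^n=G(\theta)/F(\theta)$ with $F$ and $G$ coprime, $\deg F<\rho$ and $\deg G<p-2\rho$. Choose a set $J$ of $\rho$ integers $j\in[0,5\rho)$ with $F(-ja)\neq0$. There are at least $\binom{4\rho}{\rho}$ choices. Let $\mu_j$ be the multiplicity of $x+ja$ in $G$, and put
\[n_1=n-\sum_{j\in J}(2\mu_j+1)p^j,\qquad G_1=G\prod_{j\in J}(x+ja)^{-\mu_j},\qquad F_1=F\prod_{j\in J}(x+ja)^{\mu_j+1}.\]
Then $\alpha\theta^{n_1}=G_1(\theta)/F_1(\theta)$, the polynomials $F_1$ and $G_1$ are coprime, and $\deg F_1+\deg G_1<p$. Since $0\leq n-n_1\leq2p^{5\rho}$, there are at most $3N$ possible values of $n_1$.

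The integers $n_1$ and $\deg F_1$ determine $G_1/F_1$. Indeed, for a second such fraction $G_2/F_2$, the polynomial $G_1F_2-G_2F_1$ has degree less than $p$ and vanishes at $\theta$. Now $F_1$ has at most $2\rho$ distinct roots, which leaves at most $\binom{2\rho}{\rho}$ possibilities for $J$. Finally, $J$ and $F_1$ determine the $\mu_j$, and hence $n$. So there are at most $3Np\binom{2\rho}{\rho}$ pairs $(n,J)$. The lemma follows from $\binom{4\rho}{\rho}\geq2^\rho\binom{2\rho}{\rho}$.
\end{proof}

For the rest of this section, $T\geq\log p$ is an integer. In particular $T$ is large. We set
\[L=T^5,\quad m=T^{11},\quad h=T^{20},\quad b=T^{22},\quad t=T^{54},\quad r=(m+1)t,\quad\delta=e^{-T}.\]

\begin{pro}\label{few}
Let $\mathcal A\subseteq\F_p$ have at least $T^{29}$ elements. There is a random monic polynomial $U\in P_r$, all of whose roots lie in $\mathcal A$, with the following property. For every function $\Theta:P_r\to\mathbb C$ with $|\Theta|\leq1$, at most $\exp(13r/T)$ linear forms $\xi:P_r\to\F_p$ satisfy
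\begin{equation}\label{large}
\bigl|\E\,\Theta(U)e_p(\xi(U))\bigr|\geq2\delta .
\end{equation}
\end{pro}

The bound is to be compared with the total number $p^r$ of forms. We shall reconstruct $\xi$ from a small amount of data, $t$ dimensions at a time. Each step uses a sum of independent polynomials whose Taylor coefficients are nearly uniform, one after another. This digit-by-digit mechanism is in the spirit of Lindenstrauss, Meiri and Peres \cite{lmp}.

We need four lemmas. The first is a weak form of a lemma of Konyagin \cite{kon} (see also \cite[Lemma 6]{bv}), and its proof follows his. It uses Dobrowolski's theorem \cite{dob}: for $d\geq2$, a nonzero algebraic integer of degree at most $d$ which is not a root of unity has Mahler measure at least $1+c_0(\log d)^{-3}$, where $c_0>0$ is absolute. A \emph{bit} is a uniform random element of $\{0,1\}$.

\begin{lem}\label{kon}
Let $c,\gamma\in\F_p^*$, where $\gamma$ has order greater than $T^3$. If the $\eps_{\ell,i}$ are independent bits, then
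\[\sum_{\ell=0}^{L-1}\sum_{i=1}^{T^4}\eps_{\ell,i}\,c\gamma^\ell\]
takes each value with probability at most $(1+1/p)/p$.
\end{lem}

\begin{proof}
Let $y\in\F_p^*$, and let $x_\ell\in(-p/2,p/2)$ be the integer representing $y\gamma^\ell$, for $0\leq\ell<L$. Put $d=2T$. We claim that $|x_\ell|\geq p/d$ for some $\ell$.

Suppose not. As $2^d>p$, there are monic polynomials $A_1$, $A_2$ of degree less than $d$, with coefficients $0,\pm1$, such that $A_1(\gamma)=A_2(\gamma^{T^3})=0$ in $\F_p$. The $x_\ell$ satisfy the recurrences with characteristic polynomials $A_1(X)$ and $A_2(X^{T^3})$ modulo $p$, and hence, by their size, over $\mathbb Z$. Extend $(x_\ell)$ to an infinite sequence by the first recurrence. The second continues to hold, since its defect satisfies the first and has at least $d$ initial zeros. Thus $(x_\ell)$ satisfies the recurrence given by the monic greatest common divisor $A\in\mathbb Z[X]$ of the two polynomials, and so $A(\gamma)=0$ in $\F_p$.

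The complex roots of $A_2$ have modulus at most $2$, so $A$ has Mahler measure at most $2^{d/T^3}$. By Dobrowolski's theorem, $A$ is a product of cyclotomic polynomials and a power of $X$. Hence $\gamma^n=1$ for some $n$ with $\varphi(n)<d$. Then $n\leq2d^2\leq T^3$, a contradiction.

By the claim, every nontrivial Fourier coefficient of the law of our sum has modulus at most $\cos(\pi/2T)^{T^4}\leq e^{-T^2}\leq p^{-2}$. Fourier inversion completes the proof.
\end{proof}

Fix $\mathcal B\subseteq\mathcal A$ with $|\mathcal B|=b$, and let $D=\prod_{\beta\in\mathcal B}(x-\beta)$. By a \emph{ratio} we mean a quotient of two monic divisors of $D$.

\begin{lem}\label{points}
There are distinct points $z_1,\dots,z_{2m}\in\mathcal A\setminus\mathcal B$ such that the following hold for each $i$.

$(i)$ There is a ratio $v_i$ such that $v_i(z_j)=1$ for $j<i$ and $\gamma_i:=v_i(z_i)$ has order greater than $T^3$.

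$(ii)$ There are a set $J_i\subseteq\{1,\dots,b\}$ of size $h$ and ratios $u_{ij}$, $j\in J_i$, such that $u_{ij}$ equals $1$ at all of $z_1,\dots,z_{2m}$, and $u_{ij}-1$ vanishes to order exactly $j$ at $z_i$.
\end{lem}

\begin{proof}
The polynomial $D$ has $2^b\geq p^{2m+h}$ monic divisors. Once $z_1,\dots,z_{i-1}$ are chosen, two distinct divisors $F$, $G$ agree at these points. Put $v_i=F/G$. The nonzero polynomials $F^n-G^n$ with $1\leq n\leq T^3$ have at most $T^6b=T^{28}$ roots in all. Take for $z_i$ a new point of $\mathcal A\setminus\mathcal B$ which is none of these roots. This gives $(i)$.

Next take a set of at least $p^h$ divisors which agree at all $2m$ points. Let $J$ be the set of orders of vanishing at $z_i$ of the differences $F-G$ of distinct members. A member is determined by its Taylor coefficients at $z_i$ with indices in $J$, so $|J|\geq h$. The corresponding quotients $F/G$ give $(ii)$.
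\end{proof}

We can now define $U$. Let $\Omega$ be the set of integer vectors $w=(n_1,\dots,n_{2m};\ell_1,\dots,\ell_{2m})$ with $n_i\geq0$ and $0\leq\ell_i<L$ for all $i$, and $n_i+n_{m+i}=t$ for $i\leq m$. For independent bits $\eps=(\eps_{ij})$, put
\[U(w,\eps)=D^{2m(L+h)}\prod_{i=1}^{2m}\Bigl((x-z_i)^{n_i}\,v_i^{\ell_i}\prod_{j\in J_i}u_{ij}^{\eps_{ij}}\Bigr).\]
This is a monic polynomial with roots in $\mathcal A$, of degree at most $mt+4m(L+h)b<r$. We obtain $U$ by taking $w$ uniform in $\Omega$ and independent of $\eps$. For a linear form $\xi$, write
\[\Phi(\xi,w)=\E_\eps\,\Theta(U(w,\eps))\,e_p\bigl(\xi(U(w,\eps))\bigr).\]

An \emph{assignment} $\sigma$ prescribes the values $n_i$ for $i$ in some set $I\subseteq\{1,\dots,m\}$. The other indices $i\leq m$ are \emph{free}. Let $\Omega_\sigma$ be the set of $w\in\Omega$ which agree with $\sigma$. For such $w$, the polynomial $U(w,\eps)$ lies in the space
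\[V_\sigma=\prod_{i\in I}(x-z_i)^{n_i}(x-z_{m+i})^{t-n_i}\cdot P_{r-|I|t},\]
so $\Phi(\xi,w)$ depends only on the restriction of $\xi$ to $V_\sigma$.

A \emph{run at $z_i$} is a list of $L$ elements of $\Omega$ which have the same $n_1,\dots,n_{2m}$ and the same $\ell_1,\dots,\ell_{i-1}$, and in which $\ell_i$ takes each of its $L$ values. Its \emph{height} is $n_i$. By Lemma \ref{points}, the members of a run satisfy
\begin{equation}\label{lead}
U(w,\eps)=c\,\gamma_i^{\ell_i}(x-z_i)^{n_i}+\text{higher powers of }x-z_i,
\end{equation}
where $c\neq0$ depends only on the run. A run of height $n$ \emph{covers} the integers in $n+J_i$. A \emph{cover at $z_i$} is a family of at most $t/T^{18}$ runs at $z_i$ which together cover all but at most $3t/T^2$ of the integers in $[0,t)$.

\begin{lem}\label{cover}
Suppose that $\sigma$ has at least $T^9$ free indices, and that $\mathcal G\subseteq\Omega_\sigma$ satisfies $|\mathcal G|\geq\delta|\Omega_\sigma|$. Then for some free $i$, the set $\mathcal G$ contains a cover at $z_i$ and a cover at $z_{m+i}$.
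\end{lem}

\begin{proof}
Say that $n\in[0,t]$ is \emph{missing} at $z_j$ if $\mathcal G$ contains no run of height $n$ at $z_j$. Suppose that for each free $i$ there is $i^*\in\{i,m+i\}$ such that more than $(t+1)/T^2$ heights are missing at $z_{i^*}$. Choose $w\in\Omega_\sigma$ at random, first all the $n_j$ and then $\ell_1,\ell_2,\dots$ in turn. If $n_{i^*}$ is missing at $z_{i^*}$, then, whatever the earlier choices, some value of $\ell_{i^*}$ rules out $w\in\mathcal G$. As the $n_{i^*}$ are independent and uniform,
\[\frac{|\mathcal G|}{|\Omega_\sigma|}\leq\Bigl(1-\frac1{T^2L}\Bigr)^{T^9}\leq e^{-T^2}<\delta,\]
which is false. So for some free $i$, at most $(t+1)/T^2$ heights are missing at each of $z_i$ and $z_{m+i}$.

At either point, select runs from $\mathcal G$ for as long as one can be found which covers at least $h/T^2=T^{18}$ new integers of $[0,t)$. At most $t/T^{18}$ runs are selected. Let $Z\subseteq[0,t)$ be the set left uncovered, and let $J$ be $J_i$ or $J_{m+i}$ as appropriate. Count the pairs $(n,j)\in[0,t]\times J$ with $n+j\in Z$. Each element of $Z$ which is at least $b$ gives $h$ pairs. A missing $n$ gives at most $h$ pairs, and any other $n$ gives at most $h/T^2$. Hence $|Z|\leq b+2(t+1)/T^2\leq3t/T^2$.
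\end{proof}

\begin{lem}\label{ext}
Let $i$ be free for $\sigma$, and let $\sigma'$ be obtained from $\sigma$ by prescribing $n_i=n^*$. Fix covers at $z_i$ and $z_{m+i}$ contained in $\Omega_\sigma$. Then a linear form on $V_{\sigma'}$ has at most $\exp(8t/T)$ extensions $\xi$ to $V_\sigma$ such that $|\Phi(\xi,w)|\geq\delta$ for all $w$ in the two covers.
\end{lem}

\begin{proof}
Put $\tau_1=x-z_i$ and $\tau_2=x-z_{m+i}$. The space $V_{\sigma'}$ consists of the elements of $V_\sigma$ divisible by $\tau_1^{n^*}\tau_2^{t-n^*}$, and has codimension $t$. Keep only the runs at $z_i$ of height less than $n^*$ and the runs at $z_{m+i}$ of height less than $t-n^*$. List each member of each of these runs $T^4$ times, obtaining $w_1,\dots,w_s$ with $s\leq2t/T^9$. With independent families of bits $\eps^{(1)},\dots,\eps^{(s)}$, let
\[Y=\sum_{k=1}^sU(w_k,\eps^{(k)})=Y_1+Y_2,\]
where $Y_1$ and $Y_2$ come from the runs at $z_i$ and at $z_{m+i}$ respectively. Since $n_i+n_{m+i}=t$ on $\Omega$, we have $\tau_2^{t-n^*}\mid Y_1$ and $\tau_1^{n^*}\mid Y_2$. So the class of $Y$ modulo $V_{\sigma'}$ determines the two independent variables $Y_1\bmod\tau_1^{n^*}$ and $Y_2\bmod\tau_2^{t-n^*}$.

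Consider $Y_1$, and condition on all bits whose first index is not $i$. If $w_k$ belongs to a run of height $n$, give the bit $\eps^{(k)}_{ij}$ the \emph{level} $n+j$. Write $u_{ij}=1+c_j\tau_1^j+\cdots$ with $c_j\neq0$. By (\ref{lead}), the coefficient of $\tau_1^e$ in $Y_1$ is a function of the bits of level less than $e$, plus the sum of the terms $\eps^{(k)}_{ij}c\,c_j\gamma_i^{\ell_i}$ over the bits of level $e$. If $e<n^*$ is covered, then a run covering it has been kept, and contributes a sum of the kind treated in Lemma \ref{kon}. Given the bits of lower level, this coefficient therefore takes each value with probability at most $(1+1/p)/p$.

The same holds for $Y_2$, and in all at least $t-6t/T^2$ of the $t$ relevant coefficients are covered. Revealing the bits level by level, we find that $Y$ lies in any given class modulo $V_{\sigma'}$ with probability at most $p^{-t}H$, where
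\[H=(1+1/p)^tp^{6t/T^2}\leq\exp(7t/T).\]
Here we used $\log p\leq T\leq p$.

The extensions of the given form are $\xi_0+\chi$, where $\xi_0$ is one of them and $\chi$ runs over the dual of $V_\sigma/V_{\sigma'}$. By independence, $\prod_k\Phi(\xi_0+\chi,w_k)=\E\,\Psi\,e_p(\chi(Y))$, where the random variable $\Psi$ does not depend on $\chi$ and $|\Psi|\leq1$. Parseval's identity gives
\[\sum_\chi\prod_{k=1}^s|\Phi(\xi_0+\chi,w_k)|^2\leq p^t\sum_{y\in V_\sigma/V_{\sigma'}}\mathbb P(Y\in y)^2\leq H .\]
The number of extensions in question is thus at most $\delta^{-2s}H\leq\exp(8t/T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{few}]
Let $\xi$ satisfy (\ref{large}). Then $\mathcal G=\{w:|\Phi(\xi,w)|\geq\delta\}$ has density at least $\delta$ in $\Omega$. Starting from the empty assignment, perform the following step $m-T^9$ times. Given $\sigma$ such that $\mathcal G$ has density at least $\delta$ in $\Omega_\sigma$, take a free index $i$ and two covers in $\mathcal G\cap\Omega_\sigma$ from Lemma \ref{cover}. Then prescribe a value of $n_i$ for which the density is still at least $\delta$. Record $i$, this value, and the two covers.

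A cover has at most $t/T^{13}$ members, and $|\Omega|+1\leq\exp(T^{12})$. So the number of possible records of one step is at most $m(t+1)\exp(2t/T)\leq\exp(3t/T)$. The last space $V_\sigma$ has dimension $(T^9+1)t$, and so carries at most $\exp(2mt/T)$ linear forms. Given all the records and the restriction of $\xi$ to this space, we recover $\xi$ by going through the steps backwards. By Lemma \ref{ext} there are at most $\exp(8t/T)$ choices each time. The number of $\xi$ is therefore at most $\exp((3+2+8)mt/T)$.
\end{proof}

We now obtain our estimate for exponential sums.

\begin{pro}\label{sum}
Let $T\geq\log p$ be an integer with $T^{66}\leq p$, and let $N\geq p^{T^{66}}$. Then for all $\alpha\in K^*$, $M\in\mathbb Z$ and $\omega\in\mathbb R$,
\[\Bigl|\sum_{M\leq n<M+N}e^{2\pi i\omega n}\,e_p(\Tr(\alpha\theta^n))\Bigr|\leq3Ne^{-T}.\]
\end{pro}

\begin{proof}
The integer $r$ is even. Put $\rho=r/2$, so that $5\rho\leq5T^{65}\leq p$. Take $U$ from Proposition \ref{few} with $\mathcal A=\{-ja:0\leq j<5\rho\}$, and let $\Theta(U)=e^{2\pi i\omega\nu(U)}$. Let $W$ be an independent uniform choice among the $2^{\rho-1}$ monic divisors of $\prod_{0\leq j<\rho-1}(x+ja)$. Then $0\leq\nu(UW)\leq p^{5\rho}$, so replacing $n$ by $n+\nu(UW)$ in the summand changes the sum by at most $2p^{5\rho}$. Averaging and using (\ref{nu}), we bound the modulus of the sum by
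\[2p^{5\rho}+\sum_{M\leq n<M+N}\E_W\bigl|\E_U\,\Theta(U)e_p(\xi_{n,W}(U))\bigr|,\]
where $\xi_{n,W}(Y)=\Tr(\alpha\theta^nW(\theta)Y(\theta))$ for $Y\in P_r$. If $\alpha\theta^n$ is not degenerate, the $2^{\rho-1}$ forms $\xi_{n,W}$ are distinct, and so at most $\exp(13r/T)$ of them satisfy (\ref{large}). By Lemma \ref{deg}, our bound is at most
\[2p^{5\rho}+N\bigl(2\delta+2^{1-\rho}e^{26\rho/T}+3p\,2^{-\rho}\bigr)\leq3\delta N. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $T=\lfloor(\log p)^{3/2}\rfloor$, so that Proposition \ref{sum} applies. By Lemma \ref{trace}, the number to be estimated is
\[p^{-s}\sum_{y\in\F_p^s}e_p\Bigl(-\sum_iy_ic_i\Bigr)\sum_{M\leq n<M+N}e_p\Bigl(\Tr\Bigl(\alpha_0\theta^n\sum_iy_i\theta^i\Bigr)\Bigr).\]
The term $y=0$ gives $N/p^s$. For $y\neq0$ we have $\sum y_i\theta^i\neq0$, because $s\leq p$. The inner sum then has modulus at most $3Ne^{-T}\leq9N\exp(-(\log p)^{3/2})$.
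\end{proof}

\section{Other intervals and other moduli}

This section has two parts. We first show that Theorem \ref{main} fails for intervals which are much shorter, and then pass from one prime to several. The first result extends the fact that the Bell numbers have $p-1$ consecutive zeros modulo $p$ (see \cite{lay}).

\begin{pro}\label{sharp}
Let $M_0$ be as in Lemma \ref{trace}. For every $k\geq1$, the prime $p$ divides $B_n(a)$ for at least $p^k/(2\cdot k!)$ integers $n\in[M_0,M_0+p^k)$.
\end{pro}

\begin{proof}
If the base $p$ digits of $n$ have sum at most $p-2$, then $\theta^n$ is a polynomial in $\theta$ of degree at most $p-2$. So $p\mid B_{M_0+n}(a)$ by (\ref{tr}). The number of such $n<p^k$ is $\binom{p-2+k}{k}\geq(p-1)p^{k-1}/k!$.
\end{proof}

\begin{rem}
For $k=\lfloor\log p/(2\log\log p)\rfloor$ we have $k!\leq\sqrt p$. We obtain an interval of length $\exp((\log p)^{2-o(1)})$ in which the residue $0$ has frequency at least $1/(2\sqrt p)$. Hence the exponent $100$ in Theorem \ref{main} cannot be replaced by any number less than $2$.
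\end{rem}

Now let $p_1,\dots,p_k$ be distinct primes not dividing $a$, each larger than a suitable absolute constant. Let $K_i$ and $\theta_i$ correspond to $p_i$. Write $R=K_1\times\dots\times K_k$ and $\theta=(\theta_1,\dots,\theta_k)$, and for $\beta\in R$ put
\[\psi(\beta)=\prod_ie_{p_i}(\Tr\beta_i),\qquad\phi(\beta)=\frac1N\sum_{M\leq n<M+N}\psi(\beta\theta^n).\]
As in the work of Bourgain, Glibichuk and Konyagin \cite{bgk}, we study the additive structure of the set on which $\phi$ is large. We use three standard facts about finite nonempty subsets of an abelian group \cite[Chapters 2 and 6]{tv}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) If $\Delta\geq2$ and $s_1-s_2=s_3-s_4$ has at least $|S|^3/\Delta$ solutions in $S$, then some $A\subseteq S$ has $|A|\geq\Delta^{-O(1)}|S|$ and $|A-A|\leq\Delta^{O(1)}|A|$.
\item (Pl\"unnecke--Ruzsa) If $|A-A|\leq\Delta|A|$, then $|A-A-A-A|\leq\Delta^4|A|$.
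\item (Ruzsa) $|X-Z|\,|Y|\leq|X-Y|\,|Y-Z|$.
\end{itemize}
Write $\lambda\cdot A=\{\lambda y:y\in A\}$. In a group of odd order, $|A-A|\leq\Delta|A|$ implies
\begin{equation}\label{dil}
|A-\lambda\cdot A|\leq\Delta^{1+4\log_2\lambda}|A|\qquad(\lambda=1,2,\dots),
\end{equation}
an estimate of a type due to Bukh \cite{bukh}. To see this, write $\lambda=2\lambda'+\iota$ with $\iota\in\{0,1\}$, and take $X=A-\iota\cdot A$, $Y=2\cdot A$ and $Z=2\lambda'\cdot A$. The last two facts give $|A-\lambda\cdot A|\leq\Delta^4|A-\lambda'\cdot A|$, and (\ref{dil}) follows by induction.

\begin{pro}\label{several}
Let $T\geq\max_i\log p_i$ be an integer such that $T^{200^k}\leq\min(p_1,\dots,p_k,\log N)$. Then $|\phi(\alpha)|\leq3e^{-T}$ for every nonzero $\alpha\in R$.
\end{pro}

\begin{proof}
The case $k=1$ follows from Proposition \ref{sum}. Let $k\geq2$, and write $p=p_1$ and $R=K_1\times R'$. By induction, applied with $T^{200}$ in place of $T$,
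\begin{equation}\label{axes}
|\phi(\beta)|\leq3\exp(-T^{200})\quad\text{for nonzero $\beta$ in $K_1\times\{0\}$ or in $\{0\}\times R'$.}
\end{equation}
Suppose that $\alpha\neq0$ and $|\phi(\alpha)|>3e^{-T}$. Then $\alpha_1\neq0$.

Apply Proposition \ref{few} with $T^3$ in place of $T$, with $\mathcal A=\{-ja:0\leq j<T^{87}\}$ and $\Theta=1$. Thus $r=(T^{33}+1)T^{162}\leq p$. Put $s=r/T^2$ and $\kappa=e^{-r/T}$. Let $U_1,\dots,U_{2s}$ be independent copies of $U$. By Fourier inversion, $\sum(-1)^jU_j$ takes each value with probability at most
\[p^{-r}\bigl(e^{13r/T^3}+p^r(2e^{-T^3})^{2s}\bigr)\leq\kappa^{-1}p^{-r}.\]
By (\ref{nu}), the same is true of $Y=\sum(-1)^j\alpha\theta^{\nu(U_j)}$, which lies in the group
\[\Gamma=\{\alpha_1F(\theta_1):F\in P_r\}\times R' .\]
Since $\nu(U)\leq\exp(T^{89})$, shifting the interval shows that $|\E\,\phi(\alpha\theta^{\nu(U)})|\geq e^{-T}$. By H\"older's inequality,
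\[\E\,\phi(Y)=\frac1N\sum_n\bigl|\E\,\psi(\alpha\theta^{n+\nu(U)})\bigr|^{2s}\geq e^{-2sT}=\kappa^2 .\]
Let $\Sigma(\lambda)=\{\beta\in\Gamma:|\phi(\beta)|\geq\lambda\}$ and $S=\Sigma(\kappa^3)$. Then $Y\in S$ with probability at least $\kappa^3$, and so $|S|\geq\kappa^4p^r$.

For $X\subseteq\Sigma(\lambda)$, the Cauchy--Schwarz inequality in $n$ gives
\begin{equation}\label{cs}
\sum_{\beta,\beta'\in X}|\phi(\beta-\beta')|\geq\lambda^2|X|^2 .
\end{equation}
Suppose that the elements of $X\subseteq\Sigma(\kappa^7)$ have a common component in $K_1$, or a common component in $R'$. Then (\ref{axes}) and (\ref{cs}) give $|X|\leq2\kappa^{-14}\leq\kappa^{-15}$. In particular $|\Sigma(\kappa^7)|\leq\kappa^{-15}p^r$. On the other hand, (\ref{cs}) with $X=S$ shows that at least $\kappa^7|S|^2$ pairs from $S$ have their difference in $\Sigma(\kappa^7)$. So $s_1-s_2=s_3-s_4$ has at least $\kappa^{29}|S|^4p^{-r}\geq\kappa^{33}|S|^3$ solutions in $S$. We obtain $A\subseteq S$ with
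\[|A|\geq\kappa^{O(1)}p^r,\qquad|A-A|\leq\kappa^{-O(1)}|A|,\]
where the implied constants are absolute.

Each of the two projections of $A$ has at least $\kappa^{15}|A|$ elements. Multiplication by $p$ kills $K_1$ and is injective on $R'$, so $|A-p\cdot A|\geq\kappa^{30}|A|^2$. Comparing this with (\ref{dil}) gives $p^r\leq\kappa^{-O(\log p)}=p^{O(r/T)}$. This is false, since $T$ is large.
\end{proof}

Lemma \ref{trace} and the orthogonality of characters now give the following.

\begin{cor}\label{sqfree}
Under the hypotheses of Proposition \ref{several}, let $q=p_1\cdots p_k$ and $M\geq0$. For every integer $c$, the number of $n\in[M,M+N)$ with $B_n(a)\equiv c\bmod q$ differs from $N/q$ by at most $3Ne^{-T}$.
\end{cor}

\section{Applications}

We apply our results to the residue class left open in Wilf's conjecture, and to the factorization of the integers $B_n(a)$.

\subsection{Wilf's conjecture}

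The class $2944838\bmod3145728$ is one of the two left open in \cite{dlo}, and it contains no known zero of $f$. One might hope to remove it by finding a prime which divides no $f(n)$ with $n$ in this class. No large prime has this property, and the obstruction appears early.

\begin{cor}
Let $p$ be a sufficiently large prime and let $1\leq Q\leq p$. Every residue class modulo $Q$ contains an integer $n$ with $0\leq n\leq\exp((\log p)^{100})$ and $p\mid f(n)$.
\end{cor}

\begin{proof}
Let $N=\lceil\exp((\log p)^{100})\rceil$ and $T=\lfloor(\log p)^{3/2}\rfloor$. Detect both congruences by additive characters, and use Proposition \ref{sum} with $\omega\in Q^{-1}\mathbb Z$. The number of solutions in $[0,N)$ is at least $(N/Q-1)/p-3Ne^{-T}$, which is positive.
\end{proof}

\subsection{Prime divisors}

From now on $a\neq0$ is fixed, $x$ is a large integer, and
\[T=\lfloor(\log x)^{1/40000}\rfloor,\qquad z=e^{T/4}.\]
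Corollary \ref{sqfree} applies on $[1,x]$ to any one or two primes between $\log x$ and $2z$. For these primes the conjectured periods exceed $x$, so periodicity is of no help.

\begin{cor}
For all but $O(x/\log\log x)$ positive integers $n\leq x$, the number $B_n(a)$ is divisible by at least $10^{-5}\log\log x$ distinct primes.
\end{cor}

\begin{proof}
We use Tur\'an's method. Let $\mathcal P$ be the set of primes in $[\log x,z]$, and let $g(n)$ count those which divide $B_n(a)$. By Mertens' theorem, $\lambda:=\sum_{p\in\mathcal P}1/p\sim(\log\log x)/40000$. Corollary \ref{sqfree} gives
\[\sum_{n\leq x}(g(n)-\lambda)^2\ll x\lambda+xz^2e^{-T}\ll x\lambda,\]
and the result follows from Chebyshev's inequality.
\end{proof}

\subsection{Square values}

The same information is enough for the square sieve of Heath-Brown \cite{hb}.

\begin{cor}
The number of positive integers $n\leq x$ for which $|B_n(a)|$ is a square is $O\bigl(x\exp(-(\log x)^{c})\bigr)$, where $c=10^{-5}$.
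\end{cor}

\begin{proof}
Fix a sign. Let $\mathcal P$ now be the set of primes in $[z,2z]$, define $g(n)$ as before, and put $G(n)=\sum_{p\in\mathcal P}\bigl(\frac{\pm B_n(a)}{p}\bigr)$. For distinct $p,p'\in\mathcal P$, Corollary \ref{sqfree} gives
\[\sum_{n\leq x}\Bigl(\frac{\pm B_n(a)}{pp'}\Bigr)\ll xz^2e^{-T}=x/z^2 .\]
Hence $\sum_{n\leq x}G(n)^2\ll x|\mathcal P|$. The same corollary gives $\sum_{n\leq x}g(n)\ll x$. If $\pm B_n(a)$ is a square, then $G(n)+g(n)=|\mathcal P|$, so one of the two terms is at least $|\mathcal P|/2$. This happens for $O(x/|\mathcal P|)$ values of $n$, and $|\mathcal P|\gg z/\log z$.
\end{proof}

\end{document}
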